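\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Critical Ising--Kac dynamics above four dimensions]{Scaling Limits of the Critical Kawasaki and Glauber Dynamics of the Ising--Kac Model Above Four Dimensions}
\author{Claude}
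\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equilibrium dynamics of the Ising--Kac model on $\Z^d$, $d\ge5$, with a large but fixed interaction range and exactly at the critical temperature. For an explicit gradient Kawasaki dynamics, we prove that the magnetization field on the length scale $L$ and the time scale $L^4$ converges to the linear stochastic Cahn--Hilliard equation. For arbitrary local nearest-neighbour exchange rates, we prove that the dynamical exponent of the field is $4$. For arbitrary local Glauber rates, we prove convergence on the time scale $L^2$ to the stochastic heat equation. Finally, we show that the Glauber spectral gap vanishes linearly at the critical temperature. The proofs rest on an estimate for the third cumulant which is uniform in the external field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

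In the Ising--Kac model each spin interacts weakly with all spins within distance $\gamma^{-1}$. The Kawasaki dynamics exchanges spins and conserves the magnetization, while the Glauber dynamics flips single spins. Giacomin, Lebowitz and Presutti \cite{GLP} conjectured that, in one dimension and near the critical temperature, the fluctuations of the Kawasaki dynamics are governed by the stochastic Cahn--Hilliard equation
\begin{equation}\label{SCH}
\partial_tX=\Delta\big(-\kappa\Delta X+\lambda X^3+rX\big)+\sqrt2\,\nabla\cdot\xi .
\end{equation}
Wu \cite{Wu} proved a version of this conjecture in which the spin system is replaced by a regularized equation of fluctuating hydrodynamics.

On the length scale $L$ and in dimension $d$, power counting gives $\lambda\approx\gamma^4L^{4-d}$. For $d\le3$ one must therefore let $\gamma\to0$ together with $L\to\infty$, and \eqref{SCH} describes a sequence of models approaching mean field theory. The physical question behind the conjecture concerns one fixed model at its own critical point. For $d\ge5$ the theory of dynamic critical phenomena \cite{HH} gives a precise prediction: the cubic term disappears, the time scale is $L^z$ with $z=4$ for Kawasaki dynamics and $z=2$ for Glauber dynamics, and the limits are
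\begin{align}
\partial_tX&=-D\kappa\,\Delta^2X+\sqrt{2D}\,\nabla\cdot\xi&&(z=4),\label{modelB}\\
\partial_tX&=D\kappa\,\Delta X+\sqrt{2D}\,\xi&&(z=2).\label{modelA}
\end{align}
Here $\xi$ is a vector-valued, respectively scalar, space-time white noise. The goal of this paper is to derive these equations from the spin system, with $\gamma$ fixed, in every dimension $d\ge5$.

\subsection{Main results}
The following assumption is in force throughout.
\begin{description}
\item[Assumption (A1)] We have $d\ge5$. The function $J:\R^d\to[0,\infty)$ is bounded, piecewise continuous, supported in $[-1,1]^d$, invariant under the symmetries of $\Z^d$, and bounded below by a positive constant near the origin. The parameter $\gamma\in(0,\gamma_0]$ is fixed, where $\gamma_0=\gamma_0(d,J)$ is sufficiently small.
\end{description}
Let $J_\gamma$ be the probability distribution on $\Z^d\setminus\{0\}$ proportional to $J(\gamma\,\cdot)$. Let $\mu_\beta$ be the free Gibbs state on $\{-1,1\}^{\Z^d}$ with formal weight $\exp(\frac\beta2\sum_{x,y}J_\gamma(x-y)\sigma_x\sigma_y)$. We write $\beta_c$ for its critical point, $\mu=\mu_{\beta_c}$ and $G(x)=\mu[\sigma_0\sigma_x]$. By the lace expansion of Sakai \cite{Sak07,Sak22}, there are $\theta_\gamma$, with $\theta_\gamma\to0$ as $\gamma\to0$, and $\kappa=\kappa_\gamma>0$ such that
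\begin{equation}\label{sakai}
G(x)\le\mathbf 1_{x=0}+\theta_\gamma\jb x^{2-d},\qquad G(x)\sim\kappa^{-1}\mathsf g(x)\quad\text{as }|x|\to\infty .
\end{equation}
Here $\jb x=1+|x|$ and $\mathsf g$ is the Green function of $-\Delta$ on $\R^d$.

The fluctuation field is
\[
X_L(\phi)=L^{-1-d/2}\sum_x\phi(x/L)\sigma_x,\qquad\phi\in\mathcal S(\R^d).
\]
For a dynamics started from $\mu$, we write $X_L(t,\phi)$ for its value at time $L^zt$. The stationary solution of \eqref{modelB} or \eqref{modelA} is the centred Gaussian process with
\[
\E[X(0,\phi)X(t,\phi)]=\mathcal C_{z,D}(t,\phi):=\int_{\R^d}\frac{|\hat\phi(k)|^2}{\kappa|k|^2}\,e^{-D\kappa|k|^zt}\,\frac{dk}{(2\pi)^d},\qquad t\ge0 .
\]

Let $\sigma^x$ be $\sigma$ with the spin at $x$ flipped, and let $\sigma^{x,y}$ be $\sigma$ with the spins at $x$ and $y$ exchanged. In our first dynamics a spin is exchanged with the nearest opposite spin in a coordinate direction:
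\begin{equation}\label{gen}
\cL_{\rm gr}f(\sigma)=\frac18\sum_x\sum_{e\in\{\pm e_1,\dots,\pm e_d\}}\frac{g_x(\sigma)}{r}\big(f(\sigma^{x,x+re})-f(\sigma)\big),
\end{equation}
where $g_x=\exp(-2\beta_c\sigma_x(J_\gamma*\sigma)_x)$ and $r=r(x,e,\sigma)=\min\{n\ge1:\sigma_{x+ne}=-\sigma_x\}$. We check in Section \ref{sec-5} that this dynamics is reversible and of gradient type.

\begin{theorem}\label{thm-1}
For the Kawasaki dynamics \eqref{gen} started from $\mu$, and with $z=4$, the process $X_L$ converges in law in $D([0,\infty);\mathcal S'(\R^d))$ to the stationary solution of \eqref{modelB} with $D=1$.
\end{theorem}

Next consider the usual generators
\[
\cL_{\rm Kaw}f=\sum_{x\sim y}c_{x,y}(\sigma)\big(f(\sigma^{x,y})-f(\sigma)\big),\qquad
\cL_{\rm Glau}f=\sum_xc_x(\sigma)\big(f(\sigma^x)-f(\sigma)\big).
\]
We call the rates \emph{admissible} if they are strictly positive, local, translation covariant and reversible for $\mu$. The Metropolis and heat-bath rates are examples.

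\begin{theorem}\label{thm-2}
For $\cL_{\rm Kaw}$ with admissible rates, started from $\mu$, and with $z=4$, the processes $X_L$ are tight. There are $0<D_-\le D_+<\infty$ such that for all $\lambda>0$ and $\phi\in\mathcal S$, as $L\to\infty$,
\[
\int_0^\infty e^{-\lambda t}\mathcal C_{4,D_+}(t,\phi)\,dt-o(1)\le\int_0^\infty e^{-\lambda t}\,\E[X_L(0,\phi)X_L(t,\phi)]\,dt\le\int_0^\infty e^{-\lambda t}\mathcal C_{4,D_-}(t,\phi)\,dt+o(1).
\]
\end{theorem}

In particular, the field is frozen on times $o(L^4)$ and decorrelates on times much larger than $L^4$.

\begin{theorem}\label{thm-3}
For $\cL_{\rm Glau}$ with admissible rates, started from $\mu$, and with $z=2$, the process $X_L$ converges in law in $D([0,\infty);\mathcal S'(\R^d))$ to the stationary solution of \eqref{modelA}. The constant $D\in(0,\infty)$ is given by \eqref{mobility}.
\end{theorem}

Finally, let $\partial_xf=\frac12\sigma_x(f(\sigma)-f(\sigma^x))$. This function does not depend on $\sigma_x$.

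\begin{theorem}\label{thm-4}
There is $C<\infty$ with the following property. If $\beta<\beta_c$ and $\nu$ is the Ising measure with couplings $\beta J_\gamma$ on a finite subset of $\Z^d$, with any boundary condition and any site-dependent external field, then
\[
\Var_\nu(f)\le\frac C{\beta_c-\beta}\sum_x\nu[(\partial_xf)^2]\qquad\text{for all }f.
\]
The spectral gap of the heat-bath dynamics for $\mu_\beta$ lies between $C^{-1}(\beta_c-\beta)$ and $C(\beta_c-\beta)$.
\end{theorem}

\begin{remark}
For the non-gradient rates of Theorem \ref{thm-2} we obtain the exponent, but we do not prove convergence. Our arguments do not cover $d=4$ or the nearest-neighbour interaction.
\end{remark}

\subsection{Key ideas and technical comments}
We observe the spins through Gaussian noise, with signal strength $t$. Given the observation, they form an Ising model in a random field, at distance of order $t$ from criticality. Its correlation length is at most about $t^{-1/2}$, so $t$ plays the role of a renormalization scale.

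\textbf{Uniform third cumulant estimates.}
At scale $t$ the covariance is of order $t^{-1}$, so the natural size of the third cumulant is $t^{-3/2}$. We gain a positive power of $t$, uniformly in the field. A tree diagram bound would give such a gain only for $d>6$. We use instead that the variance of a linear observable, as a function of the field, is bounded and semiconvex. The semiconvexity constant is a quartic diagram, which is small for $d>4$, and a bounded semiconvex function has a small derivative.

\textbf{Integration by parts at the critical point.}
The gain makes the nonlinear effects summable over scales. This gives Theorem \ref{thm-4}, and for smooth $h$ it gives an approximate identity
\[
\mu[(h,\sigma)f]\approx\sum_x(G*h)(x)\,\mu[w_x\,\partial_xf],
\]
where $(w_x)$ is a stationary field of mean one. For a Gaussian measure the identity is exact with $w_x=1$.

\textbf{Identification of the drift.}
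Tested against $f$, the drift of the fluctuation field has the form of the right-hand side, with another weight in place of $w$. For Kawasaki dynamics, $\partial_xf$ varies slowly among the sites of equal spin, and only the mean of the weight matters. For Glauber dynamics, we match the weights by a corrector.

\subsection{Critical fluctuations of the dynamical Ising--Kac model}
\

\textbf{Glauber dynamics.}
In the limit $\gamma\to0$, convergence to the dynamical $\Phi^4_d$ model was proved in \cite{BPRS,FR} for $d=1$, in \cite{MW} for $d=2$ and in \cite{GMW} for $d=3$.

\textbf{Kawasaki dynamics.}
For $d=1$, Iberti \cite{Ib} obtained a conditional result, Wu \cite{Wu} treated the fluctuating hydrodynamic equation, and the preprint of Zhang \cite{Zh} treats the lattice model. In these works, too, the microscopic interaction vanishes in the limit. In our setting it does not, and the local statistics of $\mu$ are not those of a product measure.

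\subsection{Comments on the literature}
\

\textbf{Critical models of fixed range.}
Gaussianity of the static scaling limits is due to Aizenman \cite{Ai} and Fr\"ohlich \cite{Fr} for $d\ge5$, and to Aizenman and Duminil-Copin \cite{ADC} for $d=4$. Lubetzky and Sly \cite{LS} proved polynomial mixing of critical Glauber dynamics in the plane. The work closest to Theorem \ref{thm-4} is that of Bauerschmidt and Dagallier \cite{BD}. For $d\ge5$ they bound the inverse log-Sobolev constant by a power of $(\beta_c-\beta)^{-1}$, with an exponent that depends on the constant in the mean field bound for the susceptibility. Sharp exponents for hierarchical models are obtained in \cite{BB}. We know of no earlier scaling limit for the critical dynamics of a fixed finite-range Ising model on $\Z^d$.

\textbf{Stochastic localization.}
The observation process is Eldan's stochastic localization \cite{El}; see also \cite{CE,BBD}. Its combination with the inequality of Ding, Song and Sun \cite{DSS} is taken from \cite{BD}. The fact that third moments govern the evolution of the covariance goes back to \cite{El}, and formula \eqref{stein} is in the spirit of the martingale embeddings of \cite{EMZ}.

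\textbf{Equilibrium fluctuations.}
Proposition \ref{prop-BG} is a critical version of the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. For the non-gradient theory under mixing conditions, see \cite{VY,KL}. The rates \eqref{gen} are a variant of Spitzer's long-range exclusion process \cite{Sp}. The idea of moving a particle from hole to hole, used in Lemma \ref{lem-hardy}, comes from the work of Spohn and Yau \cite{SY} on the diffusivity near criticality.

\subsection{Structure of the paper}
Section \ref{sec-2} fixes notation and introduces the localization. Section \ref{sec-3} contains the uniform estimates and the proof of Theorem \ref{thm-4}. The integration by parts formula is derived in Section \ref{sec-4}. Theorems \ref{thm-1} and \ref{thm-2} are proved in Section \ref{sec-5}, and Theorem \ref{thm-3} in Section \ref{sec-6}. Appendix \ref{app} contains the martingale argument common to both dynamics.

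\section{Preliminaries}\label{sec-2}

\subsection{Notations}
For functions on subsets of $\Z^d$, we write $(\cdot,\cdot)$ for the inner product and $|\cdot|_q$ for the $\ell^q$ norm. A function $A$ on $\Z^d$ is identified with the matrix $A(x-y)$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable, $\tau_x$ for the shift, and $\partial f=(\partial_xf)_x$. A function of $\sigma$ is \emph{even} if it is invariant under $\sigma\mapsto-\sigma$. Constants in $\lesssim$ may depend on $d$, $J$, $\gamma$, the rates and the test functions. We fix
\[
\eps=\frac1{100d},\qquad a=\frac1{16d},\qquad\frac1p=\frac12-\frac1{32d^2}.
\]
For a random field $V=(V_x)$ and $L\ge1$ we put $\omega(x)=\jb{x/L}^{3/2}$ and
\[
\|V\|_2=\Big(\sum_x\E V_x^2\Big)^{1/2},\qquad\|V\|_*=L^{\frac d2-\frac dp}\Big(\sum_x\omega(x)^p\,\E|V_x|^p\Big)^{1/p}.
\]
Since $\frac12-\frac1p<\frac1{2d}$, H\"older's inequality gives
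\begin{equation}\label{holder}
\|V\|_2\lesssim\|V\|_*,\qquad\big|(\|V_x\|_p)_x\big|_{2d/(d+2)}\lesssim L\|V\|_* .
\end{equation}
We also use the finite energy property of $\mu$: modifying $k$ given spins changes $\mu$ by a density at most $C^k$, and $k$ given spins take prescribed values with probability at most $e^{-ck}$.

\subsection{Correlation inequalities}
Let $\nu$ be a ferromagnetic Ising measure with an arbitrary external field. Let $\Gamma$ be the two-point function of a model in zero field whose couplings are at least as large. The FKG inequality, the inequality of Ding, Song and Sun \cite{DSS} and Griffiths' inequality give
\begin{equation}\label{dss}
0\le\Cov_\nu(\sigma_x,\sigma_y)\le\Gamma(x,y).
\end{equation}
The functions $\sum_x\|\partial_xf\|_\infty\sigma_x\pm f$ are increasing, so FKG also gives
\begin{equation}\label{fkg}
|\Cov_\nu(f,g)|\le\sum_{x,y}\|\partial_xf\|_\infty\|\partial_yg\|_\infty\Gamma(x,y).
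\end{equation}
In particular $\mu$ is mixing, and hence ergodic. In zero field, with two-point function $\Gamma$, the fourth joint cumulant $U_4$ of the spins satisfies the bounds of Lebowitz \cite{Le} and Aizenman \cite{Ai},
\begin{equation}\label{tree4}
-2\sum_y\prod_{i=1}^4\Gamma(x_i,y)\le U_4(x_1,x_2,x_3,x_4)\le0 .
\end{equation}

Let $A=\alpha*\alpha$, where $\alpha$ is the uniform distribution on a centred cube of side about $c\gamma^{-1}$. We choose $c=c(J)$ so that $J_\gamma>0$ on the support of $A$ minus the origin. Then $A$ is positive semidefinite, $A\ge0$ pointwise, $|A|_1=1$, and $A(0)\to0$ as $\gamma\to0$. Fix $t_0\in(0,1]$ with $t_0A\le\frac12\beta_cJ_\gamma$ away from the origin, and put $T=t_0+1$.

For $0<t\le t_0$, let $G_t\le G$ be the zero-field two-point function on $\Z^d$ for the couplings $\beta_cJ_\gamma-tA$, and let $\bar A_t=A$. For $t_0<t\le T$, let $G_t=G_{t_0}$ and $\bar A_t=\beta_c(\mathbf 1_{\{0\}}+J_\gamma)$. Define the convolution exponential
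\[
\Phi_t=\exp_*\Big(\int_t^T\bar A_r*G_r\,dr\Big).
\]
Apart from \eqref{sakai}, the smallness of $\gamma$ is used only in the next lemma.

\begin{lemma}\label{lem-G}
Let $R_t=t^{-1/2-\eps}$. For $0<t\le t_0$ and every $n\ge0$,
\begin{align}
|G_t|_1&\le\frac{1+\eps}t,&\sum_x\jb{x/R_t}^nG_t(x)&\lesssim_nt^{-1},\label{Gt}\\
|\Phi_t|_{4/3}&\lesssim t^{-3/8-\eps},&\sum_x\jb{x/R_t}^n\Phi_t(x)&\lesssim_nt^{-1-\eps}.\label{Phit}
\end{align}
\end{lemma}

\begin{proof}
First replace $\beta_c$ by a slightly smaller $\beta$, so that $\chi_t=|G_t|_1$ is finite. We have
\[
-\partial_tG_t(x)=(G_t*A*G_t)(x)+\tfrac12\sum_{u,v}A(u-v)U_4(0,x,u,v).
\]
By \eqref{tree4}, $-\partial_t\chi_t\ge\chi_t^2(1-(G*A*G)(0))$. By \eqref{sakai} and $d\ge5$,
\[
(G*A*G)(0)\le A(0)+2\theta_\gamma+C_d\theta_\gamma^2\le\eps/(1+\eps)
\]
for small $\gamma$. Hence $1/\chi_t\ge t/(1+\eps)$. Letting $\beta\uparrow\beta_c$ proves the first bound.

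Finite susceptibility implies exponential decay \cite{Si}, so $\mathsf m_n(t)=\sum_xx_1^nG_t(x)$ is finite. It vanishes for odd $n$. Let $n\ge2$ be even and suppose that $\mathsf m_i\lesssim t^{-1}R_t^i$ for $i<n$. From $-\partial_tG_t\le G_t*A*G_t$ we get
\[
-\partial_t\mathsf m_2\le\frac{2+2\eps}t\,\mathsf m_2+Ct^{-2},\qquad-\partial_t\mathsf m_n\le\frac{2+2\eps}t\,\mathsf m_n+C_nt^{-2}R_t^n\quad(n\ge4).
\]
Integrating from $t$ to $t_0$ gives $\mathsf m_n\lesssim t^{-1}R_t^n$ in both cases. This proves \eqref{Gt}.

Next, $|\Phi_t|_1=\exp\int_t^T|\bar A_r|_1|G_r|_1\,dr\lesssim t^{-1-\eps}$. The law $\Phi_t/|\Phi_t|_1$ is compound Poisson. By \eqref{Gt}, the $n$-th cumulant of a coordinate is $O(\int_t^Tr^{-1}R_r^n\,dr)=O(R_t^n)$, which gives the second bound in \eqref{Phit}. Finally, $G_r^{1/3}\lesssim\jb x^{-1}$, and splitting the sum at $|x|=r^{-1/2}$ gives $\sum_xG_r^{4/3}\lesssim r^{-1/2}$. The first bound in \eqref{Phit} follows from $\Phi_t=\mathbf 1_{\{0\}}+\int_t^T\bar A_r*G_r*\Phi_r\,dr$ and Young's inequality.
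\end{proof}

\subsection{The localization process}
For $0\le s\le t_0$, let $\fM_s$ be the class of measures
\[
\nu(\sigma)\propto\exp\big(\tfrac12(\sigma,\mathcal J\sigma)+(y,\sigma)\big)
\]
on $\{-1,1\}^\Lambda$, where $\Lambda\subset\Z^d$ is finite, $y\in\R^\Lambda$ is arbitrary, $\mathcal J$ is symmetric, and
\[
(t_0-s)A\le\mathcal J\le\beta_cJ_\gamma-sA\qquad\text{entrywise off the diagonal}.
\]
Fix $\nu\in\fM_s$. For $s\le t\le t_0$, let $A_t$ be the restriction of $A$ to $\Lambda$. For $t_0<t\le T$, let $A_t$ equal $\mathcal J-(t_0-s)A$ off the diagonal and $\beta_c$ on it. Each $A_t$ is positive semidefinite, and $0\le A_t\le\bar A_t$ entrywise.

Let $\sigma$ have law $\nu$ and put $Y_t=\int_s^tA_r\sigma\,dr+W_t$, where $W$ is an independent Gaussian martingale with covariance $\int_s^tA_r\,dr$. Let $(\cF_t)$ be the filtration of $Y$. The law of $\sigma$ given $\cF_t$ is
\[
\nu_t(\sigma)\propto\nu(\sigma)\exp\Big((Y_t,\sigma)-\frac12\int_s^t(\sigma,A_r\sigma)\,dr\Big).
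\]
Thus $\nu_t\in\fM_{t\wedge t_0}$, and $\nu_T$ is a product measure. We write $\Sigma_t$ for the covariance matrix of $\nu_t$, $K_{n,t}$ for its $n$-th cumulant tensor, $K_n=K_{n,s}$, and $c_t(f)=(\Cov_{\nu_t}(f,\sigma_x))_x$. By \eqref{dss}, $0\le\Sigma_t\le G_t$ entrywise.

The process $N_t=Y_t-\int_s^tA_r\nu_r[\sigma]\,dr$ is an $(\cF_t)$-martingale with bracket $A_t\,dt$, and It\^o's formula gives $d\nu_t[f]=(c_t(f),dN_t)$. Therefore
\begin{equation}\label{var}
\Var_\nu(f)=\E\Var_{\nu_t}(f)+\int_s^t\E\big(c_r(f),A_rc_r(f)\big)\,dr .
\end{equation}
For $h\in\R^\Lambda$, the \emph{flow started from $h$ at time $s$} is defined by
\begin{equation}\label{flow}
u_t=h+\int_s^tA_rM_r\,dr,\qquad M_t=\Sigma_tu_t .
\end{equation}

\begin{lemma}\label{lem-flow}
Let $s>0$. Then $|u_t|\le\Phi_s*|h|$ pointwise, $dM_t=K_{3,t}(u_t,\cdot,dN_t)$, and $(u_t,c_t(f))$ is a martingale. Moreover,
\begin{align}
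\Cov_\nu(f,(h,\sigma))&=\E\big(M_T,\partial f(\sigma)\big),\label{stein}\\
|K_3(x_1,x_2,x_3)|&\le\sum_y\Phi_s(x_1-y)\Phi_s(x_2-y)\Phi_s(x_3-y),\label{tree3}\\
K_4(h,h,h,h)&\ge-2\big|\Phi_s*|h|\big|_4^4 .\label{K4}
\end{align}
\end{lemma}

\begin{proof}
The pointwise bound follows by iterating \eqref{flow}. For fixed $v$, the function $\Psi_t(v)=\log\nu_t[e^{(v,\sigma)}]$ satisfies
\[
d\Psi_t(v)=(b,dN_t)-\tfrac12(b,A_tb)\,dt,\qquad b=\nabla\Psi_t(v)-\nabla\Psi_t(0).
\]
Expand in $v$ and put $k_t=K_{3,t}(v,v,\cdot)$. We obtain
\begin{align*}
d\Sigma_t&=K_{3,t}(\cdot,\cdot,dN_t)-\Sigma_tA_t\Sigma_t\,dt,\\
dK_{3,t}(v,v,v)&=K_{4,t}(v,v,v,dN_t)-3K_{3,t}(v,v,A_t\Sigma_tv)\,dt,\\
dK_{4,t}(v,v,v,v)&=K_{5,t}(v,v,v,v,dN_t)-4K_{4,t}(v,v,v,A_t\Sigma_tv)\,dt-3(k_t,A_tk_t)\,dt .
\end{align*}
Likewise, the drift of $c_t(f)=\nu_t[f\sigma]-\nu_t[f]\nu_t[\sigma]$ is $-\Sigma_tA_tc_t(f)$.

Since $\dot u_t=A_t\Sigma_tu_t$, the processes $M_t$, $(u_t,c_t(f))$ and $K_{3,t}(u_t,u_t,u_t)$ are martingales, and $K_{4,t}(u_t,u_t,u_t,u_t)$ is a supermartingale. At time $T$ all cumulant tensors are diagonal and $c_T(f)=\Sigma_T\,\nu_T[\partial f]$. This gives \eqref{stein}. A $\pm1$ variable has third cumulant at most $1$ in absolute value, and fourth cumulant at least $-2$. This gives \eqref{K4} and, after polarization, \eqref{tree3}.
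\end{proof}

By \eqref{stein} and \eqref{Phit}, $|c_s(f)|_2^2\lesssim s^{-2-2\eps}\nu[|\partial f|_2^2]$. Applying this to each $\nu_r$ in \eqref{var}, and the product Poincar\'e inequality to $\nu_T$, we get the preliminary bound
\begin{equation}\label{crude}
\Var_\nu(f)\lesssim s^{-1-2\eps}\,\nu[|\partial f|_2^2],\qquad\nu\in\fM_s .
\end{equation}
This is the Poincar\'e form of the estimate of \cite{BD}.

\section{Uniform estimates}\label{sec-3}

In this section $0<s\le t_0$ and $\nu\in\fM_s$. All constants are independent of $s$ and $\nu$.

\subsection{Uniform third cumulant estimates}

\begin{lemma}\label{lem-inj}
We have $|K_3(h_1,h_2,h_3)|\lesssim s^{-5/4-2\eps}|h_1|_2|h_2|_2|h_3|_2$.
\end{lemma}

\begin{proof}
Let $|h|_2=1$, and let $q(\theta)$ be the variance of $(h,\sigma)$ under the measure proportional to $e^{\theta(h,\sigma)}\nu$. This measure belongs to $\fM_s$ for every $\theta\in\R$. Hence $0\le q\le2/s$ by \eqref{Gt}. By \eqref{K4}, Young's inequality and \eqref{Phit},
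\[
q''\ge-2|\Phi_s|_{4/3}^4\ge-B,\qquad B=Cs^{-3/2-4\eps}.
\]
Thus $2/s\ge q'(0)\theta-B\theta^2/2$ for all $\theta$, and so $q'(0)^2\le4B/s$. Since $q'(0)=K_3(h,h,h)$, polarization completes the proof.
\end{proof}

The bracket of $M_t$ involves a Hilbert--Schmidt norm, which is larger than the norm in Lemma \ref{lem-inj}. We show that part of the gain survives. Define $(\mathcal Kh)(x)=|K_3(h,x,\cdot)|_2$.

\begin{proposition}\label{prop-HS}
We have $|\mathcal Kh|_2\lesssim s^{-3/2+2a}|h|_2$. If $\delta\in(0,1]$ and $s\ge\delta L^{-2}$, then also
\[
|\omega\,\mathcal Kh|_p\le C_\delta\,s^{-3/2+a}|\omega h|_p .
\]
\end{proposition}

\begin{proof}
Put $\varrho=s^{-1/2-2\eps}=s^{-\eps}R_s$. By \eqref{tree3},
\begin{equation}\label{far}
|K_3(x,y,\cdot)|_2\le|\Phi_s|_1(\Phi_s*\Phi_s)(x-y).
\end{equation}
By Lemma \ref{lem-G}, every polynomial moment of $\Phi_s*\Phi_s$ or $\Phi_s*\Phi_s*G_s$ over $\{|x|>\varrho\}$ is $O(s^n)$ for every $n$.

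\textbf{Step 1. A self-bounding inequality.}
Let $|h|_2=1$, $H=K_3(h,\cdot,\cdot)$ and $\tilde\sigma=\sigma-\nu[\sigma]$. Then $|\mathcal Kh|_2=\|H\|_{\rm HS}$, and
\[
\|H\|_{\rm HS}^2=\Cov_\nu\big((h,\sigma),(\tilde\sigma,H\tilde\sigma)\big),\qquad\partial_x(\tilde\sigma,H\tilde\sigma)=2(H\tilde\sigma)_x-2\sigma_xH_{xx}.
\]
The Cauchy--Schwarz inequality, \eqref{Gt} and \eqref{crude} give
\begin{equation}\label{self}
\|H\|_{\rm HS}^4\lesssim s^{-2-2\eps}\tr\big(H(\Sigma_s+I)H\big).
\end{equation}

\textbf{Step 2. The unweighted bound.}
Let $r=s^{-1/2+1/(4d)}$. Write $\Sigma_s=\Sigma'+\Sigma''$, where $\Sigma'$ keeps the entries with $|x-y|\le r$. By \eqref{sakai}, $\Sigma'+I$ has operator norm $O(r^2)$, and the rows $v_y$ of $\Sigma''$ satisfy $|v_y|_2^2\lesssim r^{4-d}$. We have
\[
\|\Sigma''H\|_{\rm HS}^2=\sum_y|K_3(h,v_y,\cdot)|_2^2 .
\]
In the term indexed by $y$, split $h$ into its part within distance $\varrho$ of $y$ and the rest. By \eqref{far} and Young's inequality, the far parts contribute $O(1)$ in total. By Lemma \ref{lem-inj}, the near parts contribute at most a constant times
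\[
s^{-5/2-4\eps}\,r^{4-d}\varrho^d=s^{-5+1/d}\,s^{1/4-(2d+4)\eps}\le s^{-5+1/d}.
\]
With $\zeta=s^{3/2}\|H\|_{\rm HS}$, inequality \eqref{self} now reads $\zeta^4\lesssim s^{1/(2d)-2\eps}(\zeta^2+\zeta)$. Hence $\zeta\lesssim s^{1/(8d)}=s^{2a}$.

\textbf{Step 3. The weighted bound.}
Partition $\Z^d$ into cubes $Q$ of side $\lceil\varrho\rceil$, and let $Q^*$ be the union of $Q$ and the cubes adjacent to it, diagonals included. By Step 2 and H\"older's inequality,
\[
|\mathcal K(h\mathbf 1_{Q^*})|_p\le|\mathcal K(h\mathbf 1_{Q^*})|_2\lesssim s^{-3/2+2a}\varrho^{1/(32d)}|h\mathbf 1_{Q^*}|_p .
\]
On $Q^*$ the weight $\omega$ varies by a factor at most $C\jb{\varrho/L}^{3/2}\le C_\delta s^{-3\eps}$. Moreover $\varrho^{1/(32d)}s^{-3\eps}\le s^{-a}$. Use this estimate on each $Q$ and sum the $p$-th powers. By \eqref{far} and Young's inequality, the terms $\mathbf 1_Q\,\mathcal K(h\mathbf 1_{(Q^*)^c})$ contribute $O(|\omega h|_p)$ in total.
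\end{proof}

\subsection{Uniform estimates for the flow}

\begin{proposition}\label{prop-M}
Let $\|\cdot\|$ be either $\|\cdot\|_2$ or $\|\cdot\|_*$. In the second case assume $s\ge\delta L^{-2}$, and allow constants to depend on $\delta$. For $s\le t\le T$, the flow \eqref{flow} satisfies
\begin{equation}\label{M}
\|M_t-\Sigma_sh\|\lesssim t^a\|\Sigma_sh\|+s^{-1+a}\|h\| .
\end{equation}
\end{proposition}

\begin{proof}
The bracket of $M_t(x)$ has density at most $C|K_{3,t}(u_t,x,\cdot)|_2^2$. Apply the Burkholder--Davis--Gundy inequality at each site, then Minkowski's inequality, and then Proposition \ref{prop-HS} for $\nu_r$. This gives
\[
\|M_t-M_s\|^2\lesssim\int_s^tr^{-3+2a}\|u_r\|^2\,dr .
\]
Since $M$ is a martingale, $\|M_r\|$ is nondecreasing. So $\|u_r\|\le\|h\|+Cr\|M_r\|$ by \eqref{flow}, and
\[
\|M_t-M_s\|^2\lesssim s^{-2+2a}\|h\|^2+\int_s^tr^{-1+2a}\|M_r\|^2\,dr .
\]
The function $r^{-1+2a}$ is integrable at zero. Gronwall's inequality gives $\|M_t\|\lesssim\|M_s\|+s^{-1+a}\|h\|$, and substituting this back gives \eqref{M}.
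\end{proof}

In particular $\|M_T\|_2\lesssim s^{-1}|h|_2$. Repeating the derivation of \eqref{crude} with this bound, we obtain for all $\nu\in\fM_s$
\begin{equation}\label{sharp}
|c_s(f)|_2^2\lesssim s^{-2}\nu[|\partial f|_2^2],\qquad\Var_\nu(f)\lesssim s^{-1}\nu[|\partial f|_2^2].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-4}]
A boundary condition acts as an external field. The measure $\nu$ therefore belongs to $\fM_s$ with $s=t_0\min\{1,2(\beta_c-\beta)/\beta_c\}$, and \eqref{sharp} is the first assertion. It passes to $\mu_\beta$. The heat-bath Dirichlet form is comparable to $\mu_\beta[|\partial f|_2^2]$, so the lower bound on the gap follows.

Testing with the magnetization of a large box bounds the gap above by $C/\chi(\beta)$, where $\chi$ is the susceptibility. By \eqref{tree4} we have $\chi'\le\chi^2$, and $\chi$ diverges at $\beta_c$. Hence $\chi(\beta)\ge(\beta_c-\beta)^{-1}$.
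\end{proof}

\section{Integration by parts at the critical point}\label{sec-4}

\subsection{Passage to infinite volume}
From now on $\sigma$ has law $\mu$, and $Y$ is defined on $\Z^d$ starting from time $0$. Fix $t>0$. By \eqref{fkg} and \eqref{Gt}, the influence of a distant boundary condition on a local function tends to zero, uniformly in the field. Hence the Gibbs measure $\nu_t$ with field $Y_t$ is unique, and it depends continuously on $Y_t$ in the product topology.

The free critical measures on boxes belong to $\fM_0$. Couple them so that they converge almost surely to $\sigma$, and use the same noise. Then $\nu_t$, $\Sigma_t$ and the flows converge, being dominated by $G_t$ and $\Phi_t$. So $\nu_t$ is the law of $\sigma$ given $\cF_t$. For local $f$, the martingale statements of Lemma \ref{lem-flow} and the relations \eqref{var}, \eqref{stein}, \eqref{M} and \eqref{sharp} hold conditionally on $\cF_s$, for every $s>0$. In particular, $h$ may be $\cF_s$-measurable.

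Let $t\le t_0$. In finite volume, \eqref{var}, \eqref{fkg} and the equation for $\Sigma_t$ give two further bounds, which pass to the limit as
\begin{equation}\label{small}
\Var(\nu_t[f])\le t\,\big|G*(\|\partial_xf\|_\infty)_x\big|_2^2,\qquad0\le G-\E\Sigma_t\le t\,G*A*G .
\end{equation}
Since $G\in\ell^2$, the first bound and the density of local functions show that $\nu_t[f]\to\mu[f]$ in $L^2$ for every $f\in L^2(\mu)$. More generally, for every square integrable function $\zeta$ of $(\sigma,W)$,
\begin{equation}\label{trivial}
\E[\zeta\mid\cF_t]\to\E\zeta\quad\text{in $L^2$ as }t\to0 .
\end{equation}
To see this, condition first on $\sigma$ and $W|_{[0,t]}$; the result tends to $\E[\zeta\mid\sigma]$ in $L^2$.

Let $\mathsf M^t$ be the random matrix that maps $h$ to $M_T$ for the flow started at time $t$. It is translation covariant and invariant under $(\sigma,W)\mapsto(-\sigma,-W)$, and $0\le\mathsf M^t\le\Phi_t$ entrywise. Hence
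\[
w^t=\E\Big[t\sum_y\mathsf M^t(0,y)\,\Big|\,\sigma\Big]
\]
is a bounded even function.

\subsection{The formula}
For $\phi\in C_c^\infty(\R^d)$ and $v\in L^2(\mu)$ we put
\[
m(x)=L^{1-d/2}\phi(x/L),\qquad S_L(\phi,v;f)=\sum_xm(x)\,\mu[\tau_xv\;\partial_xf].
\]
We write $m\,\tau v$ for the field $(m(x)\tau_xv)_x$. Note that $|m|_2\lesssim L$, and that $L^{-1}\|m\,\tau v\|_*\to C_\phi\|v\|_p$, where $C_\phi>0$ if $\phi\ne0$.

\begin{proposition}\label{prop-IBP}
As $t\to0$, the functions $w^t$ converge in $L^p(\mu)$ to an even function $w$ with $\mu[w]=1$. For every $\phi\in C_c^\infty$ there are $V^L$ and $Z^L$, with $\|V^L\|_*=o(L)$ and $\|Z^L\|_2=o(1)$, such that for all local $f$
\begin{equation}\label{IBP}
\mu\big[X_L(-\kappa\Delta\phi)f\big]=S_L(\phi,w;f)+\mu[(V^L,\partial f)]+\mu[Z^Lf].
\end{equation}
\end{proposition}

\begin{proof}
Let $h=-\kappa L^{-1-d/2}(\Delta\phi)(\cdot/L)$, so that $(h,\sigma)=X_L(-\kappa\Delta\phi)$. Fix $\delta\in(0,1]$ and put
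\[
s=\delta L^{-2},\qquad g=h+sAm .
\]
Both $h$ and $g$ are $O(L^{-1-d/2})$ and are supported in a ball of radius $O(L)$. By \eqref{sakai},
\begin{equation}\label{env}
G*(|h|+|g|)\lesssim L^{1-d/2}\jb{x/L}^{2-d},\qquad|G*h-m|_2=o(L).
\end{equation}
The second statement follows by dominated convergence, since $\jb\cdot^{2-d}\in L^2(\R^d)$.

\textbf{Step 1. We show that $\|\Sigma_sg-m\|_*=o(L)$.}
Let $s'=\delta'L^{-2}$ with $\delta'<\delta$. The nonnegative field $(G-\Sigma_{s'})|h|$ is at most $G*|h|$. By \eqref{small} and $G*G\lesssim\jb x^{4-d}$, its mean is $O(\delta'L^{1-d/2})$ at every site. Therefore
\[
\limsup_{L\to\infty}L^{-2}\|\Sigma_{s'}h-m\|_2^2\lesssim\int_{\R^d}\jb y^{2-d}\min\{\jb y^{2-d},\delta'\}\,dy=:\eta(\delta')^2,
\]
and $\eta(\delta')\to0$ as $\delta'\to0$.

Start the flow from $h$ at time $s'$. By \eqref{M}, $\|M_r-m\|_2\lesssim\eta(\delta')L+o(L)$, uniformly in $r\in[s',s]$. Moreover,
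\[
\Sigma_sg-m=(M_s-m)-\Sigma_s(u_s-g),\qquad u_s-g=\int_{s'}^sA(M_r-m)\,dr-s'Am .
\]
The operator norm of $\Sigma_s$ is at most $2/s$. Hence $\limsup_LL^{-1}\|\Sigma_sg-m\|_2\lesssim\eta(\delta')+\delta'/\delta$. Letting $\delta'\to0$ gives $\|\Sigma_sg-m\|_2=o(L)$.

We now strengthen the norm. The field $\Sigma_sg-m$ is pointwise $O(L^{1-d/2})$, so its restriction to $\{|x|\le KL\}$ is $o(L)$ in $\|\cdot\|_*$ for each fixed $K$. For large $K$, outside this ball, $m$ vanishes and $|\Sigma_sg|\le L^{1-d/2}v$, where $v=L^{d/2-1}G_s*|g|$. By \eqref{env} and \eqref{Gt}, we have $v\lesssim\jb{x/L}^{-3}$ and $L^{-d}|v|_1\lesssim\delta^{-1}$. Thus
\[
L^{-d}\sum_{|x|>KL}\omega^pv^p\lesssim\delta^{-1}K^{3p/2-3(p-1)} .
\]
This tends to zero as $K\to\infty$, because $p>2$.

\textbf{Step 2. Identification of the weight.}
Now start the flow from $g$ at time $s$, and fix $t\in(0,t_0]$. In this step constants may depend on $\delta$ but not on $t$, and $o(L)$ refers to fixed $t$. By \eqref{M} and Step 1, $\|M_r-m\|_*\lesssim t^aL+o(L)$ for $s\le r\le t$. Hence
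\[
\|u_t-tAm\|_*=\Big\|h+\int_s^tA(M_r-m)\,dr\Big\|_*\lesssim t^{1+a}L+o(L).
\]
For $L\ge R_t$, \eqref{Gt} and \eqref{M} give $\|\mathsf M^tv\|_*\lesssim t^{-1}\|v\|_*$ for every $\cF_t$-measurable $v$. Since $M_T=\mathsf M^tu_t$, we obtain $\|M_T-t\mathsf M^tAm\|_*\lesssim t^aL+o(L)$.

The kernel $\Phi_t$ has all moments and $\phi$ is smooth. So replacing $(Am)(y)$ by $m(x)$ in $\sum_y\mathsf M^t(x,y)(Am)(y)$ costs $o(L)$. With $U=\E[M_T\mid\sigma]$ we arrive at
\begin{equation}\label{U}
\limsup_{L\to\infty}L^{-1}\|U-m\,\tau w^t\|_*\lesssim t^a .
\end{equation}
The field $U$ does not depend on $t$. Taking any $\phi\ne0$, we deduce from \eqref{U} that $(w^t)$ is Cauchy in $L^p(\mu)$. Its limit $w$ satisfies $\|U-m\,\tau w\|_*=o(L)$. Since $\E U=\E\Sigma_sg$, Step 1 gives $\mu[w]=1$.

\textbf{Step 3. Conclusion.}
By \eqref{stein}, $\E\Cov_{\nu_s}(f,(g,\sigma))=\mu[(U,\partial f)]$. Therefore
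\[
\mu[(h,\sigma)f]=\mu[(U,\partial f)]+\mu[Zf],\qquad Z=\E\big[\nu_s[(g,\sigma)]\,\big|\,\sigma\big]-s(Am,\sigma).
\]
By \eqref{small}, \eqref{env} and \eqref{sakai}, $\|Z\|_2\le C\delta^{1/2}$ with $C$ independent of $\delta$. Put $V^L=U-m\,\tau w$ and $Z^L=Z$, and let $\delta=\delta(L)\to0$ sufficiently slowly.
\end{proof}

\section{Convergence of the Kawasaki dynamics}\label{sec-5}

\subsection{The Dirichlet form}
Let $\ell_i^\pm=\min\{n\ge1:\sigma_{\pm ne_i}=\sigma_0\}$. By finite energy these variables have exponential tails. Kac's return time lemma, applied to each of the two signs, gives $\mu[\ell_i^\pm]=2$.

For local $f$, the function $\cL_{\rm gr}f$ has all moments. We have
\[
\mu[g_xF]=\mu[F(\sigma^x)],\qquad r(x,\pm e_i,\sigma^x)=\tau_x\ell_i^\pm(\sigma).
\]
Also $(\sigma^x)^{x,y}=\sigma^y$ whenever $\sigma_x=\sigma_y$. Flip the spin at $x$ in each term of \eqref{gen}, and pair the two directions. For local $F$ and $f$ this gives
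\begin{equation}\label{form}
\cE_{\rm gr}(F,f):=-\mu[F\,\cL_{\rm gr}f]=\frac12\sum_{x,i}\mu\Big[\frac1\ell\,(\partial_{x+\ell e_i}F-\partial_xF)(\partial_{x+\ell e_i}f-\partial_xf)\Big],\qquad\ell=\tau_x\ell_i^+ .
\end{equation}
So $\cL_{\rm gr}$ is symmetric, and the closure of $\cE_{\rm gr}$ is a regular Dirichlet form. The dynamics in Theorem \ref{thm-1} is the associated reversible Hunt process \cite{FOT}.

For a nearest-neighbour edge $e=\{x,y\}$, let $\nabla_ef=f(\sigma^{x,y})-f(\sigma)$, and put $\cE_0(f)=\sum_e\|\nabla_ef\|_2^2$. Keeping only the terms with $r=1$ shows that $\cE_0\lesssim\cE_{\rm gr}$. For admissible rates, the form $\cE_{\rm Kaw}$ is comparable to $\cE_0$.

\subsection{Replacement of the weight}

\begin{lemma}\label{lem-hardy}
Let $q=p/(p-1)<2$, and let $\ell=\tau_x\ell_i^+$. For local $f$,
\begin{align}
\|\partial_{x+\ell e_i}f-\partial_xf\|_q&\lesssim\sum_{j\ge0}e^{-cj}\|\nabla_{\{x+je_i,\,x+(j+1)e_i\}}f\|_2,\label{step}\\
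|\mu[(V,\partial f)]|&\lesssim L\|V\|_*\,\cE_0(f)^{1/2}.\label{hardy}
\end{align}
\end{lemma}

\begin{proof}
Let $x=x_0,x_1,\dots$ be an infinite self-avoiding path with edges $b_j=\{x_j,x_{j+1}\}$. Call $n$ marked if $\sigma_{x_n}=\sigma_x$. Almost surely there are infinitely many marked indices.

Let $u<v$ be consecutive marked indices. For $u\le j\le v$, let $\eta_j$ agree with $\sigma$ outside $\{x_u,\dots,x_v\}$, and let it equal $\sigma_x$ at $x_j$ and $-\sigma_x$ on the rest of this set. Then $\eta_u=\sigma^{x_v}$ and $\eta_v=\sigma^{x_u}$, and $\eta_{j+1}$ is obtained from $\eta_j$ by the exchange across $b_j$. Hence
\begin{equation}\label{tele}
2|\partial_{x_v}f-\partial_{x_u}f|\le\sum_{u\le j<v}|\nabla_{b_j}f(\eta_j)| .
\end{equation}
Fix $u\le j<v$ and the sign of $\sigma_x$. On the corresponding event, $\eta_j$ is a fixed modification of $\sigma$ at no more than three sites, and it has $v-u+1$ prescribed spins. By finite energy and H\"older's inequality, the $j$-th term of \eqref{tele}, restricted to this event, has $L^q$ norm at most $Ce^{-c(v-u)}\|\nabla_{b_j}f\|_2$. Taking a straight path and $u=0$ gives \eqref{step}.

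Since $f$ is local, $\partial_{x_n}f=0$ for large $n$. Summing \eqref{tele} over all consecutive marked pairs therefore gives $\|\partial_xf\|_q\lesssim\sum_j\|\nabla_{b_j}f\|_2$. Choose the path within bounded distance of a uniformly random ray from $x$, and average. We obtain
\[
\|\partial_xf\|_q\lesssim\sum_e\jb{\operatorname{dist}(x,e)}^{1-d}\|\nabla_ef\|_2 .
\]
By the Hardy--Littlewood--Sobolev inequality, convolution with $\jb\cdot^{1-d}$ maps $\ell^2$ boundedly into $\ell^{2d/(d-2)}$. Now \eqref{hardy} follows from H\"older's inequality and \eqref{holder}.
\end{proof}

\begin{lemma}\label{lem-repl}
Let $v\in L^p(\mu)$ be even with $\mu[v]=0$, and let $\phi\in C_c^\infty$. Then, uniformly over local $f$,
\[
|S_L(\phi,v;f)|\le o(L^2)\,\cE_0(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{hardy} and approximation in $L^p$, we may assume that $v$ is bounded. Partition $\Z^d$ into cubes $B$ of side $n$. By \eqref{hardy} again, we may replace $m$ by its average on each cube, at cost $C_nL\,\cE_0(f)^{1/2}$.

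For $x\in B$, let $\bar v_x$ be the average of $\tau_yv$ over those $y\in B$ with $\sigma_y=\sigma_x$. The field $\tau_xv-\bar v_x$ sums to zero over the sites of either sign in $B$. If $x,y\in B$ and $\sigma_x=\sigma_y$, then $\sigma^x$ and $\sigma^y$ are joined by at most $C_n$ exchanges inside $B$. By finite energy,
\[
\|\mathbf 1_{\sigma_x=\sigma_y}(\partial_xf-\partial_yf)\|_2^2\le C_n\sum_{e\subset B}\|\nabla_ef\|_2^2 .
\]
Consequently, replacing $\tau_xv$ by $\bar v_x$ also costs at most $C_n|m|_2\,\cE_0(f)^{1/2}\le C_nL\,\cE_0(f)^{1/2}$.

Since $v$ is even, $\mu[v\mathbf 1_{\sigma_0=\pm1}]=0$. By the ergodic theorem and bounded convergence, $\eta_n=\sup_x\|\bar v_x\|_p$ tends to zero. By \eqref{hardy}, the remaining term is at most $C\eta_nL^2\cE_0(f)^{1/2}$ for large $L$. Let $L\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proposition}\label{prop-BG}
For $\psi\in C_c^\infty$, uniformly over local $f$,
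\[
\Big|\mu\Big[\big(L^4\cL_{\rm gr}X_L(\psi)+X_L(\kappa\Delta^2\psi)\big)f\Big]\Big|\le o(1)\big(\|f\|_2+L^2\cE_0(f)^{1/2}\big).
\]
\end{proposition}

\begin{proof}
Put $\psi_L=\psi(\cdot/L)$ and $\ell^\pm=\tau_x\ell_i^\pm$. Sum by parts in \eqref{form} along each line, separately on the sites of each sign. This gives
\[
L^4\mu[f\,\cL_{\rm gr}X_L(\psi)]=\frac{L^{3-d/2}}2\sum_{x,i}\mu\Big[\Big(\frac{\psi_L(x+\ell^+e_i)-\psi_L(x)}{\ell^+}-\frac{\psi_L(x)-\psi_L(x-\ell^-e_i)}{\ell^-}\Big)\partial_xf\Big].
\]
The difference in parentheses equals $\frac12(\ell^++\ell^-)L^{-2}(\partial_i^2\psi)(x/L)$ plus a remainder. The $L^p$ norm of the remainder is $O(L^{-3})$, and it decays exponentially with the distance from $x$ to the support of $\psi_L$. By \eqref{hardy}, the right-hand side is therefore
\[
\sum_iS_L(\partial_i^2\psi,w_i;f)+O\big(L\,\cE_0(f)^{1/2}\big),\qquad w_i=\tfrac14(\ell_i^++\ell_i^-).
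\]
Each $w_i$ is even and has mean one, so Lemma \ref{lem-repl} allows us to replace it by $w$. We conclude by \eqref{IBP} with $\phi=\Delta\psi$, and \eqref{hardy}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm-1}]
We apply Lemma \ref{lem-app} with $F_L=X_L(\phi)$. Condition (i) is trivial. Condition (ii) follows from Proposition \ref{prop-BG} and $\cE_0\lesssim\cE_{\rm gr}$. The jumps of $X_L(\phi)$ are $O(L^{-1-d/2})$, and its bracket has density
\[
\frac{L^{2-d}}2\sum_{x,e}\frac{g_x}r\Big(\phi\Big(\frac{x+re}L\Big)-\phi\Big(\frac xL\Big)\Big)^2 .
\]
We have $\mu[g_xr]=\mu[\ell_i^\pm]=2$. By Taylor's formula and the ergodic theorem, the density converges in $L^1$ to $2\|\nabla\phi\|_{L^2}^2$. This is condition (iii) with $D=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Tightness is part of Lemma \ref{lem-app}. Let $\langle\phi,\psi\rangle_\kappa=\langle\phi,(-\kappa\Delta)^{-1}\psi\rangle_{L^2}$, with norm $\|\cdot\|_\kappa$. By \eqref{sakai}, $\mu[X_L(\phi)X_L(\psi)]\to\langle\phi,\psi\rangle_\kappa$. The Laplace transform in the theorem equals
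\[
\mathcal R_L=\sup_{f\text{ local}}\big\{2\mu[X_L(\phi)f]-\lambda\|f\|_2^2-L^4\cE_{\rm Kaw}(f)\big\}.
\]
Let $I(D)=\int_0^\infty e^{-\lambda t}\mathcal C_{4,D}(t,\phi)\,dt$. Optimizing frequency by frequency and using the density of $C_c^\infty$, we have
\begin{align*}
I(D)&=\sup_{\psi\in C_c^\infty}\big\{2\langle\phi,\psi\rangle_\kappa-\lambda\|\psi\|_\kappa^2-D\|\nabla\psi\|_{L^2}^2\big\}\\
&=\inf_{\psi\in C_c^\infty}\big\{\lambda^{-1}\|\phi-\kappa\Delta^2\psi\|_\kappa^2+D^{-1}\|\nabla\psi\|_{L^2}^2\big\}.
\end{align*}
The rates are bounded, so $\limsup_LL^4\cE_{\rm Kaw}(X_L(\psi))\le D_+\|\nabla\psi\|_{L^2}^2$ for some finite $D_+$. Taking $f=X_L(\psi)$ gives $\liminf_L\mathcal R_L\ge I(D_+)$.

Conversely, \eqref{form}, \eqref{step} and H\"older's inequality give a constant $D_->0$, independent of $\psi$, such that
\[
L^4|\cE_{\rm gr}(X_L(\psi),f)|\le\big(D_-^{-1/2}\|\nabla\psi\|_{L^2}+o(1)\big)L^2\cE_{\rm Kaw}(f)^{1/2}.
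\]
Together with Proposition \ref{prop-BG}, this yields
\[
\mu[X_L(\phi)f]\le\big(\|\phi-\kappa\Delta^2\psi\|_\kappa+o(1)\big)\|f\|_2+\big(D_-^{-1/2}\|\nabla\psi\|_{L^2}+o(1)\big)L^2\cE_{\rm Kaw}(f)^{1/2}.
\]
Maximizing over $f$ and then minimizing over $\psi$ gives $\limsup_L\mathcal R_L\le I(D_-)$.
\end{proof}

\section{Convergence of the Glauber dynamics}\label{sec-6}

With $b=2c_0$, the Glauber Dirichlet form is $\cE(F,f)=\sum_x\mu[\tau_xb\;\partial_xF\,\partial_xf]$. So $\cE(f)$ is comparable to $\|\partial f\|_2^2$. Let $\mathcal D$ be the space of continuous functions $u$ with $\sum_x\|\partial_xu\|_\infty<\infty$. It is contained in the domain of $\cL_{\rm Glau}$, and it is preserved by $(\lambda-\cL_{\rm Glau})^{-1}$ for some large $\lambda$, which we fix \cite[Theorem I.3.9]{Li}.

For $u\in\mathcal D$ put $u^\sharp=\sum_x\partial_0\tau_xu$. Since $\phi$ is smooth,
\begin{equation}\label{grad}
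\Big\|\partial\sum_xm(x)\tau_xu-m\,\tau u^\sharp\Big\|_2=o(L).
\end{equation}
Let $\mathcal H$ be the closure in $L^2(\mu)$ of $\{u^\sharp:u\text{ local}\}$. It contains $1=(\sigma_0)^\sharp$. It also contains $u^\sharp$ for every $u\in\mathcal D$, as one sees by freezing distant spins. With $w$ from Proposition \ref{prop-IBP}, define
\begin{equation}\label{mobility}
D=\min\big\{\mu[bv^2]:v\in\mathcal H,\ \mu[wv]=1\big\}.
\end{equation}
Then $0<(\min b)\|w\|_2^{-2}\le D\le\mu[b]$. If $\pi$ is the minimizer, then $Dw-b\pi$ is orthogonal to $\mathcal H$.

\subsection{Two replacement lemmas}

\begin{lemma}\label{lem-orth}
If $j\in L^2(\mu)$ is orthogonal to $\mathcal H$ and $\phi\in C_c^\infty$, then $|S_L(\phi,j;f)|\le o(L)\|\partial f\|_2$, uniformly over local $f$.
\end{lemma}

\begin{proof}
Assume $\|\partial f\|_2=1$, fix $t\le t_0$, and put $\Pi f=\E[\nu_t[f]\mid\sigma]$. We treat $\Pi f$ and $f-\Pi f$ separately.

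\textbf{Step 1. The slow part.}
The gradient of $\nu_t[f]$ with respect to $Y_t=tA\sigma+W_t$ is $c_t(f)$. Moving $\sigma_x$ to any point of $[-1,1]$ shifts $Y_t$ by a vector of squared Cameron--Martin norm at most $4t$. Hence
\[
\partial_x\Pi f=\E\big[\rho_x\,t(Ac_t(f))(x)\,\big|\,\sigma\big],\qquad\E[(\rho_x-1)^2\mid\sigma]\le e^{4t}-1,
\]
where $\rho_x$ is an average of Cameron--Martin densities. By \eqref{fkg}, $\Pi f\in\mathcal D$. By \eqref{sharp}, $\|tc_t(f)\|_2\lesssim1$, and so $\|\partial\Pi f\|_2\lesssim1$. Since $c_t(f)$ is $\cF_t$-measurable,
\[
|S_L(\phi,j;\Pi f)|\lesssim L\big(\|\nu_t[j]\|_2+t^{1/2}\big).
\]
We have $\mu[j]=0$ because $1\in\mathcal H$. By \eqref{trivial}, the factor in parentheses tends to zero with $t$.

\textbf{Step 2. The fast part.}
Let $f'=f-\Pi f$. By \eqref{sharp}, $\|f'\|_2^2\le\E\Var_{\nu_t}(f)\lesssim t^{-1}$, and by Step 1, $\|\partial f'\|_2\lesssim1$.

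Choose a local $j'$ with $\|j-j'\|_2\le\eta$. There is a local function $r$ such that $\mu[rF]=\mu[j'\partial_0F]$ for all $F$. Let $u=(\lambda-\cL_{\rm Glau})^{-1}r$ and $U=\sum_xm(x)\tau_xu$. Then
\begin{equation}\label{res}
S_L(\phi,j';F)=\lambda\mu[UF]+\cE(U,F),\qquad F\in\mathcal D .
\end{equation}
Take $F=U$ and use \eqref{grad} on both sides. Since $\mu[ju^\sharp]=0$, we get
\[
\|\phi\|_{L^2}^2\,\mu[b(u^\sharp)^2]\le\lim_{L\to\infty}L^{-2}\big(\lambda\|U\|_2^2+\cE(U)\big)=\|\phi\|_{L^2}^2\,\mu[(j'-j)u^\sharp].
\]
It follows that $\|u^\sharp\|_2\lesssim\eta$ and that the limit is $O(\eta^2)$. Now take $F=f'$ in \eqref{res}. The Cauchy--Schwarz inequality gives $|S_L(\phi,j;f')|\lesssim t^{-1/2}\eta L$ for large $L$.

Let $L\to\infty$, then $\eta\to0$, and then $t\to0$.
\end{proof}

\begin{lemma}\label{lem-static}
Let $u$ be local with $\mu[u]=0$, let $\phi\in C_c^\infty$, and put $F_L=L^{-2}\sum_xm(x)\tau_xu$. Then
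\[
\big\|F_L-\mu[wu^\sharp]X_L(\phi)\big\|_2\to0 .
\]
\end{lemma}

\begin{proof}
After subtracting a multiple of $\sigma_0$ from $u$, we may assume $\mu[wu^\sharp]=0$. Write $c_s=c_s(F_L)$. We have $\|\partial_xF_L\|_\infty\lesssim L^{-1-d/2}\mathbf 1_{|x|\le CL}$. By \eqref{var}, \eqref{small} and \eqref{sharp},
\[
\|F_L\|_2^2\le C\delta+\int_{\delta L^{-2}}^{\delta^{-1}L^{-2}}\|c_s\|_2^2\,ds .
\]
So it suffices to prove that $\|c_s\|_2=o(L)$, uniformly on this interval.

Fix $t\le t_0$, and start the flow at time $s$ from an $\cF_s$-measurable $h$ with $\|h\|_2=1$. Then $\E(h,c_s)=\E(u_t,c_t)$, and
\[
u_t=\big(h+(t-s)A\Sigma_sh\big)+\int_s^tA(M_r-M_s)\,dr .
\]
The first term is $\cF_s$-measurable and has norm $O(t/s)$. By \eqref{M}, the second has norm $O(t^{1+a}/s)$. By \eqref{sharp}, $\|tc_t\|_2\lesssim L^{-1}$. Therefore
\begin{equation}\label{cs}
\|c_s\|_2\lesssim s^{-1}\big(\|\E[tc_t\mid\cF_s]\|_2+t^aL^{-1}\big).
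\end{equation}
By \eqref{stein} and \eqref{grad}, $\|tc_t-L^{-2}m\,\tau\zeta\|_2=o(L^{-1})$, where
\[
\zeta=\E\Big[t\sum_x\mathsf M^t(x,0)\,\tau_xu^\sharp\,\Big|\,\cF_t\Big].
\]
By stationarity, $\E\zeta=\mu[w^tu^\sharp]$. Now \eqref{trivial} and \eqref{cs} give
\[
\limsup_{L\to\infty}\,\sup_sL^{-1}\|c_s\|_2\lesssim\delta^{-1}\big(|\mu[w^tu^\sharp]|+t^a\big).
\]
The right-hand side tends to zero as $t\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-3}}
Let $\phi\in C_c^\infty$ and $\eta\in(0,1)$. Choose a local $u$ with $\mu[u]=0$ and $\|u^\sharp-\pi\|_2\le\eta$, and let $F_L$ be as in Lemma \ref{lem-static}. Since $\mu[w\pi]=1$, that lemma gives
\[
\limsup_{L\to\infty}\|F_L-X_L(\phi)\|_2\lesssim\eta .
\]
Next we use, in this order, \eqref{grad}, Lemma \ref{lem-orth} for $j=Dw-b\pi$, and \eqref{IBP} together with \eqref{holder}. Up to errors bounded by $(C\eta+o(1))(\|f\|_2+L\|\partial f\|_2)$, we obtain
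\[
L^2\cE(F_L,f)\approx S_L(\phi,b\pi;f)\approx D\,S_L(\phi,w;f)\approx\mu[X_L(-D\kappa\Delta\phi)f].
\]
Finally, the jumps of $F_L$ are $O(L^{-1-d/2})$. Its bracket has density $2L^2\sum_x\tau_xb\,(\partial_xF_L)^2$. By \eqref{grad} and the ergodic theorem, this converges in $L^1$ to
\[
2\mu[b(u^\sharp)^2]\,\|\phi\|_{L^2}^2=2D\|\phi\|_{L^2}^2+O(\eta).
\]
If $\eta=\eta(L)\to0$ sufficiently slowly, the three conditions of Lemma \ref{lem-app} hold. This proves the theorem. \qed

\appendix
\section{The martingale problem}\label{app}

Let $\cL$ be one of the three generators, $\cE$ its Dirichlet form, and $z$ the corresponding exponent. The following argument is standard; compare \cite[Chapter 11]{KL}.

\begin{lemma}\label{lem-app}
The processes $X_L$ are tight in $D([0,\infty);\mathcal S')$, and their limit points are continuous. Let $D>0$ and $\mathcal A=D\kappa(-\Delta)^{z/2}$. Suppose that for each $\phi\in C_c^\infty$ there are local functions $F_L$ such that:
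\begin{enumerate}
\item[(i)] $\|F_L-X_L(\phi)\|_2\to0$;
\item[(ii)] $B_L=L^z\cL F_L+X_L(\mathcal A\phi)$ satisfies $|\mu[B_Lf]|\le o(1)(\|f\|_2+L^{z/2}\cE(f)^{1/2})$, uniformly over local $f$;
\item[(iii)] the jumps of $F_L$ tend to zero uniformly, and the bracket density $L^z(\cL F_L^2-2F_L\cL F_L)$ converges in $L^1(\mu)$ to $Q(\phi)=2D\langle\phi,(-\Delta)^{z/2-1}\phi\rangle_{L^2}$.
\end{enumerate}
Then $X_L$ converges in law to the stationary Gaussian process with covariance $\mathcal C_{z,D}$.
\end{lemma}

\begin{proof}
Let $\phi\in\mathcal S$. By reversibility, on a bounded time interval the increments of $X_L(\cdot,\phi)$ are half the difference of the increments of a forward and a backward Dynkin martingale. These martingales have vanishing jumps, and by the ergodic theorem their bracket densities converge in $L^1$ to a constant. Each of them therefore converges to a Brownian motion. Tightness follows from Mitoma's criterion \cite{Mi}.

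Now let $\phi\in C_c^\infty$. Following \cite{KV}, put $v_L=(1-L^z\cL)^{-1}B_L$. Local functions are a form core, so (ii) gives $\|v_L\|_2^2+L^z\cE(v_L)\to0$. Dynkin's formula for $v_L$ then shows that $\int_0^tB_L(\sigma(L^zr))\,dr\to0$ in $L^2$. Together with (i), this shows that
\[
X_L(t,\phi)-X_L(0,\phi)+\int_0^tX_L(r,\mathcal A\phi)\,dr
\]
differs from the Dynkin martingale of $F_L$ by $o(1)$ in $L^2$. By (iii), this martingale converges to a Brownian motion with variance $Q(\phi)t$.

Let $X$ be a limit point. The corresponding expression $\mathcal N_t(\phi)$ for $X$ is then a continuous martingale with bracket $Q(\phi)t$, in the filtration of $X$. This extends to $\phi\in\mathcal S$ because $\E X(t,\phi)^2\le\mathcal C_{z,D}(0,\phi)$. As in \cite{HS},
\[
X(t,\phi)=X(0,e^{-t\mathcal A}\phi)+\int_0^td\mathcal N_r\big(e^{-(t-r)\mathcal A}\phi\big).
\]
The stochastic integrals are jointly Gaussian, and the first term tends to zero in $L^2$ as $t\to\infty$. Since $X$ is stationary, we may shift all times to infinity. This identifies $X$ as the centred Gaussian process with covariance $\mathcal C_{z,D}$.
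\end{proof}

\end{document}
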